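\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\aj}{aj}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PB}{\mathrm{PB}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\X}{\mathscr{X}}

\title{Framed mapping class groups: Finite presentability and higher finiteness properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent We prove that the stabiliser of a framing in the mapping class group of a surface of genus $g$ is finitely presented if $g\geq 10$, and more generally of type $F_k$ if $g\geq 4k+2$. The proof applies Brown's method to a slice of bounded height in a complex of handles, whose stabilisers are controlled by surface braid groups. As a consequence, the monodromy groups of non-hyperelliptic components of strata of abelian differentials are finitely presented in genus at least $10$, as are those of plane curve singularities not of type $A$ or $D$.
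\end{abstract}

\tableofcontents

\section{Introduction}

Let $S$ be a connected oriented surface of finite type, possibly with boundary and punctures. A \emph{framing} of $S$ is a nowhere vanishing vector field $\eta$, taken up to homotopy relative to the boundary. Its stabiliser $\Mod(S)[\eta]$ in the mapping class group is a \emph{framed mapping class group}. Apart from hyperelliptic and low-genus cases, the monodromy groups of strata of abelian differentials \cite{CS23} and of plane curve singularities \cite{PCS21} are groups of this kind.

\medskip\noindent In genus at least two, $\Mod(S)[\eta]$ has infinite index in $\Mod(S)$, so it has no formal reason to inherit any finiteness property. Nevertheless, Calderon and Salter \cite{CS23} proved that it is finitely generated when the genus is at least five and the framing is of holomorphic type. Randal-Williams \cite{RW14} computed the homology of framed mapping class groups in a stable range, where it is finitely generated. These results leave open the framed counterpart of a classical problem about Torelli groups:

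\begin{question}\label{question}
Are framed mapping class groups finitely presented?
\end{question}

\noindent Our main result gives a positive answer in genus at least ten, for every framing and any number of boundary components and punctures. We prove it for line fields, which include framings as a special case.

\begin{thm}\label{thm:main}
Let $\eta$ be a line field on a surface $S$ of genus $g$, and let $k\geq 1$. If $g\geq 4k+2$, then $\Mod(S)[\eta]$ is of type $F_k$. In particular, it is finitely presented if $g\geq 10$.
\end{thm}

\noindent Our method comes from the work of Genevois, Lonjou and Urech on braided Higman-Thompson groups \cite{GLU25}. They start from an action on a complex of marked subsurfaces with a height function. They use the connectivity of links to cut out a simply connected subcomplex of bounded height. They then apply Brown's method to this subcomplex, whose stabilisers are governed by braid groups.

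\medskip\noindent We follow these three steps with another complex. Call an embedded one-holed torus a \emph{flat handle} if its non-separating curves all have winding number zero. Our vertices are the systems of disjoint flat handles, and the height of a system is its number of handles. The stabiliser of a vertex is essentially a framed mapping class group of smaller genus, so an induction on the genus has no obvious starting point. The way out is that \emph{the stabilisers improve as the height increases}. Indeed, removing a handle creates a puncture of index two, and we prove:

\begin{thm}\label{thm:punctures}
Let $\eta$ be a line field on a surface $S$ of genus at least two. If the indices of $\eta$ at some $m\geq 1$ punctures are non-zero and have the same sign, then $\Mod(S)[\eta]$ is of type $F_{m-1}$.
\end{thm}

\noindent We therefore truncate the complex from below as well as from above. For finite presentability, only the heights $3$, $4$ and $5$ are kept. When $\eta$ is a framing and $S$ is compact with connected boundary, this expresses $\Mod(S)[\eta]$ as an amalgam of three finitely presented subgroups (Proposition~\ref{prop:triangle}). Combining the two theorems with \cite{CS23,PCS21}, we also obtain:

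\begin{cor}\label{cor:monodromy}
\begin{enumerate}
\item Let $\mathcal{H}$ be a non-hyperelliptic component of a stratum of abelian differentials of genus $g\geq 5$ with $n$ zeros. If $g\geq 10$ or $n\geq 3$, then the topological monodromy representation of $\pi_1^{\mathrm{orb}}(\mathcal{H})$ has finitely presented image, and its kernel is the normal closure of finitely many elements.
\item If an isolated plane curve singularity is not of type $A$ or $D$ and its Milnor fibre has genus at least $10$, then its geometric monodromy group is finitely presented.
\end{enumerate}
\end{cor}

\noindent Several ingredients are due to others. Slices between two heights were used by Brown for Thompson's group $V$ \cite{Bro92}, and the arguments on links belong to the Morse theory of \cite{BB97}. The connectivity of our complex is deduced from a theorem of Putman, by a retraction argument modelled on his treatment of partial Torelli groups \cite{Put23}. Theorem~\ref{thm:punctures} rests on a finiteness property of Abel-Jacobi kernels in surface braid groups (Proposition~\ref{prop:aj}). Such kernels appear in Walker's work on strata \cite{Wal10}, and our statement is a braided analogue of a theorem of Dimca, Papadima and Suciu on products of surface groups \cite{DPS09}. We prove it with the Bieri-Neumann-Strebel-Renz criterion. The first case of this criterion was used in \cite{EH18,CEP22} to prove the finite generation of subgroups of Torelli groups.

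\medskip\noindent We do not claim that the bound $4k+2$ is optimal, and we do not answer Question~\ref{question} in genus at most nine beyond what Theorem~\ref{thm:punctures} gives. For non-hyperelliptic components of strata in genus at least five, this leaves finitely many cases: those with $g\leq 9$ and at most two zeros.

\subsection*{Outline of the article}
Section~\ref{section:prelim} collects the finiteness criteria and the facts on line fields that we need. Theorem~\ref{thm:punctures} is proved in Section~\ref{section:punctures}. In Section~\ref{section:complex}, we construct the complex of flat handles, extract a highly connected subcomplex of bounded height, and describe its stabilisers. Theorem~\ref{thm:main} and its consequences are deduced in Section~\ref{section:final}.

\section{Preliminaries}\label{section:prelim}

\subsection{Brown's method and finiteness criteria}

A group is \emph{of type $F_k$} if it has a classifying space with finite $k$-skeleton. Thus $F_1$ means finitely generated and $F_2$ means finitely presented. Type $F_k$ is preserved by extensions, and passes to and from finite-index subgroups \cite[Section~7.2]{Geo08}. Mapping class groups of surfaces of finite type are of type $F_k$ for every $k$ \cite{Har86}. We use Brown's method in the following form.

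\begin{thm}[\cite{Bro84,Bro87}; see {\cite[Section~7.3]{Geo08}}]\label{thm:Brown}
Let a group $G$ act on a $(k-1)$-connected simplicial complex with finitely many orbits of simplices. If the stabiliser of every simplex fixes it pointwise and is of type $F_k$, then $G$ is of type $F_k$.
\end{thm}

\noindent A space is $(-1)$-connected if it is non-empty, and $n$-connectedness is an empty condition for $n\leq -2$. All our arguments on links rely on the next standard observation. It holds because, up to homotopy, only cells of dimension greater than $n$ are attached.

\begin{fact}\label{fact:attach}
Let a complex $X$ be obtained from a subcomplex $X'$ by attaching contractible complexes, disjoint outside $X'$, along $(n-1)$-connected subcomplexes. Then $\pi_j(X')\to\pi_j(X)$ is bijective for $j<n$ and surjective for $j=n$.
\end{fact}

\noindent Finally, we need the criterion of Bieri, Neumann, Strebel and Renz.

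\begin{thm}[\cite{BNS87,BR88,Ren88}]\label{thm:BNSR}
Let $G$ be the fundamental group of a finite aspherical complex $Z$, and let $K$ be a normal subgroup with $G/K$ abelian. Assume that, for every non-zero morphism $\chi:G\to\R$ vanishing on $K$, there exist a continuous map $h:\widetilde{Z}\to\R$ and a constant $R\geq 0$ such that:
\begin{itemize}
\item $h(g\cdot z)=h(z)+\chi(g)$ for all $g\in G$ and $z\in\widetilde{Z}$;
\item for all $t\in\R$ and $0\leq j\leq k-1$, every map $\mathbb{S}^j\to\{h\geq t\}$ is null-homotopic in $\{h\geq t-R\}$.
\end{itemize}
Then $K$ is of type $F_k$.
\end{thm}

\subsection{Line fields}

A \emph{surface} $S$ is the complement of finitely many interior points, its \emph{punctures}, in a compact connected oriented surface $\widehat{S}$. We denote by $\Mod(S)$ the group of isotopy classes of orientation-preserving diffeomorphisms that fix each puncture and are the identity near the boundary. The Dehn twist about a curve $\gamma$ is denoted by $T_\gamma$.

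\medskip\noindent A \emph{line field} on $S$ is a section $\eta$ of the projectivised tangent bundle. We measure angles in full turns. The \emph{winding number} $w_\eta(\gamma)\in\frac12\Z$ of an oriented simple closed curve $\gamma$ is the total rotation of its tangent with respect to $\eta$. It is invariant under isotopy, and it is an integer exactly when $\eta$ is orientable along $\gamma$. The \emph{index} of $\eta$ at a puncture $p$ is $\ind(p)=1-w_\eta(c)$, where $c$ is a small positively oriented circle around $p$. For a compact subsurface $W\subset\widehat{S}$ whose boundary avoids the punctures, the Poincar\'e-Hopf formula reads
\begin{equation}\label{eq:PH}
w_\eta(\partial W)=\chi(W)-\sum_{p\in W}\ind(p),
\end{equation}
where the left-hand side is summed over the components of the oriented boundary.

\medskip\noindent Consider the line fields that agree with $\eta$ along $\partial S$ and have the same index as $\eta$ at each puncture. Let $\Lambda(S,\eta)$ be the set of their homotopy classes relative to $\partial S$. The group $\Mod(S)$ acts on this set, and $\Mod(S)[\eta]$ denotes the stabiliser of the class of $\eta$. The angle between two such line fields is a map $S\to\R/\frac12\Z$ that vanishes on $\partial S$ and has degree zero around the punctures. Hence the group
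\[\HH(S):=H^1\big(\widehat{S},\partial\widehat{S};\tfrac12\Z\big)\cong H_1\big(\widehat{S};\tfrac12\Z\big)\]
acts simply transitively on $\Lambda(S,\eta)$. We write this action additively, with signs chosen so that $w_{\xi+x}(\gamma)=w_\xi(\gamma)+x(\gamma)$.

\medskip\noindent The same description applies to vector fields, with $\Z$ in place of $\frac12\Z$. Consequently, a framing has the same stabiliser as the line field that it spans.

\begin{fact}[Twist-linearity, \cite{Chi72,HJ89}]\label{fact:twist}
For every $\xi\in\Lambda(S,\eta)$ and every oriented simple closed curve $\gamma$, we have $T_\gamma\cdot\xi=\xi\pm w_\xi(\gamma)[\gamma]$. The sign depends only on the conventions.
\end{fact}

\subsection{Flat handles}

A \emph{handle} is a compact subsurface of the interior of $S$ with genus one and one boundary component. In particular, it contains no puncture. It is \emph{flat} (for $\eta$) if all its non-separating simple closed curves have winding number zero.

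\begin{fact}\label{fact:linear}
For every handle $H$, there is a morphism $\lambda:H_1(H;\Z)\to\frac12\Z$ such that $w_\eta(\gamma)=\lambda([\gamma])$ for every non-separating simple closed curve $\gamma\subset H$.
\end{fact}

\noindent Indeed, embed $H$ in a Euclidean torus. These curves have winding number zero for a constant line field, and $\eta|_H$ differs from that line field by a cohomology class. It follows that every handle contains a non-separating curve of winding number zero. It also follows that a handle is flat as soon as it contains two curves of winding number zero that cross exactly once.

\medskip\noindent The next lemma can be extracted from the classifications in \cite{Kaw18,LP20}. We give a direct argument.

\begin{lemma}\label{lem:flat}
Every compact subsurface $W\subset S$ of genus two with one boundary component contains a flat handle.
\end{lemma}

\begin{proof}
The obstruction to orienting $\eta$ on $W$ is a class in $H^1(W;\Z/2)$, which is either zero or dual to a non-separating curve. So it vanishes on some handle $H\subset W$. Choose curves $a,b\subset H$ crossing once, with $w_\eta(a)=0$. Then $w_\eta(b)$ is an integer. In a handle of $W$ disjoint from $H$, choose a non-separating curve $a'$ with $w_\eta(a')=0$.

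Join $a$ to $a'$ by an arc in $W$ that avoids $b$ and meets $a\cup a'$ only at its endpoints. A regular neighbourhood of the union of $a$, $a'$ and this arc is a pair of pants, bounded by copies of $a$ and $a'$ and by a third curve $c$. This curve is disjoint from $a$ and crosses $b$ once. By \eqref{eq:PH}, we have $w_\eta(c)=\pm1$.

For every $n\in\Z$, the curve $T_c^n(b)$ crosses $a$ once. By Fact~\ref{fact:twist}, its winding number is $w_\eta(b)\pm n$, which vanishes for a suitable $n$. A regular neighbourhood of $a\cup T_c^n(b)$ is then a flat handle.
\end{proof}

\section{Surfaces with many punctures}\label{section:punctures}

\subsection{Abel-Jacobi kernels in surface braid groups}

Let $M$ be a compact connected oriented surface of genus at least two, possibly with boundary. The space $C\subset M^m$ of ordered $m$-tuples of distinct points is aspherical \cite{FN62}, and its fundamental group is the pure braid group $\PB_m(M)$. The strands of a pure braid $\beta$ are loops $\beta_1,\dots,\beta_m$ in $M$. Given positive integers $a_1,\dots,a_m$, define the morphism
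\[\aj:\PB_m(M)\to H_1(M;\Z),\qquad \beta\mapsto a_1[\beta_1]+\dots+a_m[\beta_m].\]

\begin{prop}\label{prop:aj}
Every subgroup of $\PB_m(M)$ that contains $\ker(\aj)$ is of type $F_{m-1}$.
\end{prop}

\noindent It will be essential that this bound does not depend on the genus of $M$.

\begin{proof}
We may assume that $m\geq 2$. Such a subgroup is an extension of a finitely generated abelian group by $\ker(\aj)$, so it suffices to apply Theorem~\ref{thm:BNSR} to $\ker(\aj)$.

A non-zero morphism $\chi:\PB_m(M)\to\R$ vanishing on $\ker(\aj)$ has the form $\chi(\beta)=\sum_i a_i\int_{\beta_i}\omega$, where $\omega$ is a closed $1$-form on $M$ that is not exact. Integrals along continuous paths are defined by local primitives. The closed form $\Omega=\sum_i a_i\,\mathrm{pr}_i^*\omega$ is defined on the whole of $M^m$. Let $h:\widetilde{C}\to\R$ be a primitive of $\Omega$ on the universal cover of $C$. It satisfies $h(\beta\cdot z)=h(z)+\chi(\beta)$.

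\begin{claim}\label{claim:flow}
There exist a finite graph $\Delta\subset M$, a flow $(\psi_s)$ of homeomorphisms of $M$, a continuous function $\ell:M\to[0,\infty)$ vanishing exactly on $\Delta$, and a constant $B$ with the following property. For all $z\in M$ and $s\geq 0$, the integral of $\omega$ along the trajectory from $z$ to $\psi_s(z)$ is at least $s\,\ell(z)-B$.
\end{claim}

\begin{proof}
Write $M$ as a polygon with some sides glued in pairs. Each glued pair determines a loop in $M$ that crosses the corresponding edge once, and these loops generate $H_1(M;\Z)$. So $\omega$ has a non-zero period along one of them.

Gluing only this pair of sides yields an annulus $A=\R/\Z\times[0,1]$ and a quotient map $q:A\to M$. The image $\Delta:=q(\partial A)$ is a finite graph, and $q$ maps the interior of $A$ homeomorphically onto $M\setminus\Delta$. After reversing the first coordinate if necessary, the primitive of $\omega$ on the universal cover of $A$ is $(x,y)\mapsto cx+u(x,y)$. Here $c>0$, and $u$ is a continuous function on $A$. Set
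\[\psi_s(q(x,y))=q\big(x+sy(1-y),\,y\big)\quad\text{and}\quad \ell(q(x,y))=c\,y(1-y).\]
Both are well defined, since $y(1-y)$ vanishes on $\partial A$. The claim holds with $B=2\max|u|$.
\end{proof}

\begin{claim}\label{claim:halfspace}
Put $R_1=1+B\sum_i a_i$. For all $t\in\R$ and $0\leq j\leq m-2$, every map $f:\mathbb{S}^j\to\{h\geq t\}\subset\widetilde{C}$ is null-homotopic in $\{h\geq t-R_1\}$.
\end{claim}

\begin{proof}
Since $\widetilde{C}$ is contractible, $f$ extends to a map $F:\mathbb{D}^{j+1}\to\widetilde{C}$. The manifold $C$ has dimension $2m$, the polyhedron $\Delta^m$ has dimension $m$, and $j+1<m$. Push $F$ off the boundary and put it in general position. This gives a map $F'$ whose projection to $C$ avoids $\Delta^m$, through a homotopy that changes $h$ by less than $1$.

Every configuration $(z_1,\dots,z_m)$ in the image of $F'$ has at least one point outside $\Delta$. By compactness, there is an $\epsilon>0$ such that $\sum_i a_i\ell(z_i)\geq\epsilon$ on this image.

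The flow $(\psi_s)$ acts diagonally on $C$, and lifts to a flow $(\widetilde\psi_s)$ on $\widetilde{C}$. The weights $a_i$ are positive, so Claim~\ref{claim:flow} gives
\[h\circ\widetilde\psi_s\circ F'\ \geq\ h\circ F'+s\epsilon-B\sum_i a_i\qquad\text{for all } s\geq 0.\]
Thus the boundary sphere stays in $\{h\geq t-R_1\}$ at all times, and the whole disc lies in $\{h\geq t\}$ when $s$ is large.
\end{proof}

\noindent It remains to replace $C$ by a finite complex. Triangulate $M^m$ so that $M^m\setminus C$ is a full subcomplex, and let $Z$ be the union of the simplices disjoint from that subcomplex. Then $C$ deformation retracts onto $Z$ along segments, each contained in a simplex. There are finitely many simplices, and $\Omega$ has a bounded primitive on each of them. So the lifted retraction $\widetilde{C}\to\widetilde{Z}$ changes $h$ by at most a constant $R_2$.

Composing the null-homotopies of Claim~\ref{claim:halfspace} with this retraction, we see that $h|_{\widetilde{Z}}$ satisfies the hypothesis of Theorem~\ref{thm:BNSR}, with $k=m-1$ and $R=R_1+R_2$.
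\end{proof}

\subsection{Pushing punctures}

Let $\eta$ be a line field on a surface $S$ of genus at least two, and let $p_1,\dots,p_m$ be some of the punctures. Let $S'$ be obtained from $S$ by filling in $p_1,\dots,p_m$. Let $M\subset S'$ be the compact surface obtained by deleting small open discs around the remaining punctures. We have the Birman exact sequence \cite[Sections~4.2 and~9.1]{FM12}
\begin{equation}\label{eq:Birman}
1\to\PB_m(M)\to\Mod(S)\to\Mod(S')\to 1.
\end{equation}

\begin{lemma}\label{lem:push}
Every $\beta\in\PB_m(M)$ acts on $\Lambda(S,\eta)$ as the translation by
\[\tau(\beta)=\pm\sum_{i=1}^m\ind(p_i)[\beta_i]\in\HH(S),\]
where the sign depends only on the conventions.
\end{lemma}

\begin{proof}
The map $\tau$ is a morphism, so it suffices to check the statement on generators. By the Fadell-Neuwirth fibrations, $\PB_m(M)$ is generated by the braids that push one point $p_i$ along a simple loop $\gamma$ and fix the others.

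Such a braid is the mapping class $T_{\gamma_+}T_{\gamma_-}^{-1}$, where $\gamma_+$ and $\gamma_-$ are the two boundary curves of a thin annulus around $\gamma$ \cite[Section~4.2]{FM12}. Orient them like $\gamma$, so that both are homologous to $\gamma$ in $\widehat{S}$. They are disjoint, so Fact~\ref{fact:twist} shows that the braid sends $\xi\in\Lambda(S,\eta)$ to
\[\xi\pm\big(w_\xi(\gamma_+)-w_\xi(\gamma_-)\big)[\gamma].\]
The only puncture of the annulus is $p_i$. By \eqref{eq:PH}, the difference in parentheses equals $\ind(p_i)$, up to a sign fixed by the conventions.
\end{proof}

\noindent Theorem~\ref{thm:punctures} is the first half of the following statement.

\begin{prop}\label{prop:punctures}
Assume that $m\geq 1$, and that $\ind(p_1),\dots,\ind(p_m)$ are non-zero and have the same sign. Then $\Mod(S)[\eta]$ is of type $F_{m-1}$, and $\Mod(S)$ has finitely many orbits in $\Lambda(S,\eta)$.
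\end{prop}

\begin{proof}
The image of $\tau$ contains $\ind(p_1)H_1(\widehat{S};\Z)$, so it has finite index in $\HH(S)$. By Lemma~\ref{lem:push}, the set $\mathcal{O}$ of $\PB_m(M)$-orbits in $\Lambda(S,\eta)$ is finite. This proves the second assertion.

The group $\Mod(S')$ acts on $\mathcal{O}$. Let $Q$ be the stabiliser of the orbit of $\eta$, a subgroup of finite index. If $f\in\Mod(S)$ projects into $Q$, then $f\cdot\eta=\beta\cdot\eta$ for some braid $\beta$, and $\beta^{-1}f$ fixes $\eta$. Hence \eqref{eq:Birman} restricts to an exact sequence
\[1\to\ker(\tau)\to\Mod(S)[\eta]\to Q\to 1.\]
The group $\ker(\tau)$ contains the kernel of the morphism $\aj$ with weights $a_i=2|\ind(p_i)|$. So it is of type $F_{m-1}$ by Proposition~\ref{prop:aj}. The group $Q$ is of type $F_{m-1}$ as well, and the first assertion follows.
\end{proof}

\section{The complex of flat handles}\label{section:complex}

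Throughout this section, $\eta$ is a line field on a surface $S$ of genus $g$. Let $X(S,\eta)$ be the simplicial complex whose vertices are the isotopy classes of flat handles, and whose simplices are the collections that admit pairwise disjoint representatives. We call a simplex a \emph{flat system}, and its number of handles its \emph{height}. The group $\Mod(S)[\eta]$ acts on $X(S,\eta)$ and preserves the height.

\medskip\noindent Given a flat system $\sigma=\{H_1,\dots,H_m\}$, set
\[S_\sigma:=S\setminus(H_1\cup\dots\cup H_m).\]
This is a surface of genus $g-m$ with $m$ new punctures. We still denote by $\eta$ the restriction of $\eta$ to $S_\sigma$. Since $w_\eta(\partial H_i)=-1$ by \eqref{eq:PH}, we have:

\begin{fact}\label{fact:index}
The line field $\eta$ has index $2$ at each new puncture of $S_\sigma$.
\end{fact}

\noindent As usual, subsurfaces of $S$ that can be isotoped off $\sigma$ are identified, up to isotopy, with subsurfaces of $S_\sigma$. In particular, the link of $\sigma$ in $X(S,\eta)$ is $X(S_\sigma,\eta)$.

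\subsection{Connectivity}

Let $Y(S)$ be the simplicial complex whose vertices are the isotopy classes of orientation-preserving embeddings into $S$ of a fixed compact surface of genus two with one boundary component. Its simplices are the collections that admit representatives with pairwise disjoint images. This complex does not change when punctures are replaced by boundary components. We use the case $h=2$ of Putman's theorem that the complex of genus $h$ subsurfaces is $\frac{g-2h-1}{h+1}$-connected.

\begin{thm}[{\cite[Theorem~D]{Put23}}]\label{thm:Putman}
Let $n\geq -1$. If $g\geq 3n+5$, then $Y(S)$ is $n$-connected.
\end{thm}

\begin{prop}\label{prop:connected}
Let $n\geq -1$. If $g\geq 3n+5$, then $X(S,\eta)$ is $n$-connected.
\end{prop}

\begin{proof}
Let $U$ be the complex whose vertices are those of $X(S,\eta)$ and those of $Y(S)$, simplices being again given by disjointness. Using Lemma~\ref{lem:flat}, choose a flat handle inside the image of each vertex of $Y(S)$. Disjoint subsurfaces yield disjoint handles, so these choices define a simplicial retraction $U\to X(S,\eta)$. It is therefore enough to show that $U$ is $n$-connected.

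For $p\geq -1$, let $U_p$ be the subcomplex formed by the simplices with at most $p+1$ vertices in $X(S,\eta)$. Thus $U_{-1}=Y(S)$, which is $n$-connected. For $p\geq 0$, we obtain $U_p$ from $U_{p-1}$ by attaching the join $\sigma\ast Y(S_\sigma)$ along $\partial\sigma\ast Y(S_\sigma)$, for each $p$-simplex $\sigma$ of $X(S,\eta)$.

The genus of $S_\sigma$ is $g-p-1\geq 3(n-p-1)+5$. By Theorem~\ref{thm:Putman}, the complex $Y(S_\sigma)$ is $(n-p-1)$-connected. Since $\partial\sigma$ is a $(p-1)$-sphere, $\partial\sigma\ast Y(S_\sigma)$ is $(n-1)$-connected. By Fact~\ref{fact:attach} and induction on $p$, every $U_p$ is $n$-connected. We conclude because $U=U_{g-1}$.
\end{proof}

\subsection{A highly connected subcomplex of bounded height}

Let $\X$ be the barycentric subdivision of $X(S,\eta)$. Its vertices are the flat systems, and its simplices are the chains of flat systems under inclusion. Two distinct vertices of the same height are never adjacent. We denote by $\X_{[a,b]}$ the full subcomplex spanned by the vertices whose height lies between $a$ and $b$, so that $\X=\X_{[1,g]}$.

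\begin{prop}\label{prop:slice}
Let $k\geq 1$. If $g\geq 4k+2$, then $\X_{[k+1,2k+1]}$ is $(k-1)$-connected.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:connected}, the complex $\X$ is $(k-1)$-connected. We remove first the vertices of small height, and then those of large height.

\begin{claim}\label{claim:below}
For $1\leq j\leq k$, the inclusion $\X_{[j+1,g]}\subset\X_{[j,g]}$ induces a bijection on $\pi_i$ for every $i\leq k-1$.
\end{claim}

\begin{proof}
The larger complex is obtained from the smaller one by coning off the ascending links of the vertices $\sigma$ of height $j$. Such a link is spanned by the flat systems that strictly contain $\sigma$, so it is the barycentric subdivision of $X(S_\sigma,\eta)$. The genus of $S_\sigma$ is at least $g-k\geq 3(k-1)+5$. Hence the link is $(k-1)$-connected by Proposition~\ref{prop:connected}, and Fact~\ref{fact:attach} applies.
\end{proof}

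\begin{claim}\label{claim:above}
For $2k+2\leq j\leq g$, the inclusion $\X_{[k+1,j-1]}\subset\X_{[k+1,j]}$ induces a bijection on $\pi_i$ for every $i\leq k-1$.
\end{claim}

\begin{proof}
This time we cone off the descending links of the vertices $\sigma$ of height $j$. Such a link is spanned by the proper subsets of $\sigma$ with at least $k+1$ elements. Passing to complements identifies it with the barycentric subdivision of the $(j-k-2)$-skeleton of a $(j-1)$-simplex. This skeleton is $(j-k-3)$-connected, and $j-k-3\geq k-1$. Again Fact~\ref{fact:attach} applies.
\end{proof}

\noindent By Claim~\ref{claim:below}, the complex $\X_{[k+1,g]}$ is $(k-1)$-connected. By Claim~\ref{claim:above}, so is $\X_{[k+1,2k+1]}$.
\end{proof}

\subsection{Stabilisers and orbits}

Fix a flat system $\sigma=\{H_1,\dots,H_m\}$ with $1\leq m\leq g-2$. Let $G_\sigma\leq\Mod(S)$ be the subgroup preserving the isotopy class of each $H_i$. Restriction to $S_\sigma$ gives an exact sequence \cite[Section~3.6]{FM12}
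\begin{equation}\label{eq:cut}
1\to\prod_{i=1}^m\Mod(H_i)\to G_\sigma\to\Mod(S_\sigma)\to 1.
\end{equation}
Let $\Lambda_\sigma\subset\Lambda(S,\eta)$ be the set of classes for which all the $H_i$ are flat. It contains $\eta$ and is invariant under $G_\sigma$.

\begin{lemma}\label{lem:restriction}
The restriction map $\Lambda_\sigma\to\Lambda(S_\sigma,\eta)$ is a $G_\sigma$-equivariant bijection.
\end{lemma}

\begin{proof}
The map is well defined by Fact~\ref{fact:index}, and it is clearly equivariant. For $x\in\HH(S)$, the class $\eta+x$ belongs to $\Lambda_\sigma$ if and only if $x$ vanishes on the homology of every $H_i$. The map $\widehat{S}\to\widehat{S_\sigma}$ that collapses each $H_i$ to a point identifies $\HH(S_\sigma)$ with the group of such classes $x$. So $\HH(S_\sigma)$ acts simply transitively on both sets. The restriction map commutes with these two actions, hence is bijective.
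\end{proof}

\begin{prop}\label{prop:stabilisers}
Let $1\leq m\leq g-2$. The stabiliser in $\Mod(S)[\eta]$ of a flat system of height $m$ is of type $F_{m-1}$, and there are finitely many $\Mod(S)[\eta]$-orbits of such systems.
\end{prop}

\begin{proof}
Let $\sigma$ be a flat system of height $m$. Its stabiliser contains $G_\sigma\cap\Mod(S)[\eta]$ with finite index. By Lemma~\ref{lem:restriction}, the sequence \eqref{eq:cut} restricts to an exact sequence
\[1\to\prod_{i=1}^m\Mod(H_i)\to G_\sigma\cap\Mod(S)[\eta]\to\Mod(S_\sigma)[\eta]\to 1.\]
The surface $S_\sigma$ has genus at least two, and has $m$ punctures of index $2$ by Fact~\ref{fact:index}. So Proposition~\ref{prop:punctures} applies to it, and the quotient is of type $F_{m-1}$. The kernel is a product of mapping class groups. This proves the first assertion.

By the classification of surfaces, every flat system of height $m$ has the form $f\cdot\sigma$ with $f\in\Mod(S)$, and then $f^{-1}\cdot\eta\in\Lambda_\sigma$. Consider two such elements $f_1$ and $f_2$. If $f_2^{-1}\cdot\eta=uf_1^{-1}\cdot\eta$ for some $u\in G_\sigma$, then $f_2uf_1^{-1}$ belongs to $\Mod(S)[\eta]$ and sends $f_1\cdot\sigma$ to $f_2\cdot\sigma$. So the number of orbits of flat systems of height $m$ is at most the number of $G_\sigma$-orbits in $\Lambda_\sigma$. The latter is finite by Lemma~\ref{lem:restriction} and Proposition~\ref{prop:punctures}.
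\end{proof}

\section{Finite presentability}\label{section:final}

We can now apply Brown's method to the subcomplex of Proposition~\ref{prop:slice}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The group $\Mod(S)[\eta]$ acts on $\X_{[k+1,2k+1]}$, which is $(k-1)$-connected by Proposition~\ref{prop:slice}. The action preserves the height, so the stabiliser of a simplex fixes it pointwise.

Since $2k+1\leq g-2$, Proposition~\ref{prop:stabilisers} applies to all the vertices. Thus there are finitely many orbits of vertices. Their stabilisers are of type $F_k$, because all the heights are at least $k+1$.

A simplex is a chain of subsets of its top vertex $\sigma$, and there are finitely many such chains for a given $\sigma$. Consequently, there are finitely many orbits of simplices, and the stabiliser of a simplex has finite index in the stabiliser of its top vertex. We conclude by Theorem~\ref{thm:Brown}.
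\end{proof}

\begin{remark}
Some authors consider line fields up to homotopies that need not fix the boundary. The resulting stabiliser acts by translations on the set of relative classes freely homotopic to $\eta$, with kernel $\Mod(S)[\eta]$. It is thus an extension of a finitely generated abelian group by $\Mod(S)[\eta]$, and Theorems~\ref{thm:main} and~\ref{thm:punctures} hold for it too.
\end{remark}

\noindent In the basic case of a framing on a surface with connected boundary, the presentation given by Brown's method has a simple shape.

\begin{prop}\label{prop:triangle}
Let $\eta$ be a framing of a compact surface $S$ of genus $g\geq 10$ with one boundary component. Let $\{H_1,\dots,H_5\}$ be a flat system. For $m=3,4,5$, let $\Gamma_m$ be the stabiliser of the set $\{H_1,\dots,H_m\}$ in $\Mod(S)[\eta]$. Then $\Gamma_3$, $\Gamma_4$ and $\Gamma_5$ are finitely presented, and $\Mod(S)[\eta]$ is their free product amalgamated along their pairwise intersections.
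\end{prop}

\begin{proof}
The three groups are finitely presented by Proposition~\ref{prop:stabilisers}.

We show that $\Mod(S)[\eta]$ is transitive on the ordered flat systems of height $5$. Put $\sigma=(H_1,\dots,H_5)$, and write another such system as $f\cdot\sigma$ with $f\in\Mod(S)$. As in the proof of Proposition~\ref{prop:stabilisers}, it suffices to show that $\xi:=f^{-1}\cdot\eta$ lies in the $G_\sigma$-orbit of $\eta$.

By \cite{Joh80}, the formula $q_\eta([\gamma])=w_\eta(\gamma)+1$ for simple closed curves defines a quadratic form on $H_1(S;\Z/2)$, and similarly for $\xi$. The forms $q_\eta$ and $q_\xi$ have the same Arf invariant, and they agree on the homology of the handles $H_i$. So their restrictions to the orthogonal complement $V$ of these handles have the same Arf invariant, and differ by an element of $\mathrm{Sp}(V)$. This element is induced by a mapping class supported in $S_\sigma$. We may therefore assume that $q_\xi=q_\eta$. Then $\xi-\eta\in 2H_1(\widehat{S_\sigma};\Z)$. By Fact~\ref{fact:index} and Lemmas~\ref{lem:push} and~\ref{lem:restriction}, this translation is realised by an element of $G_\sigma$, as required.

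By Lemma~\ref{lem:flat}, every flat system of height at most $5$ extends to one of height $5$. So the triangle with vertices $\{H_1,\dots,H_m\}$, $m=3,4,5$, is a strict fundamental domain for the action on $\X_{[3,5]}$. This complex is simply connected by Proposition~\ref{prop:slice}. Hence the group is the direct limit of the stabilisers of the faces of this triangle \cite[Corollary~II.12.21]{BH99}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:monodromy}]
Let $S$ be the surface underlying a differential in $\mathcal{H}$, punctured at its $n$ zeros, and let $\eta$ be the framing given by the horizontal vector field. Since $g\geq 5$ and $\mathcal{H}$ is not hyperelliptic, \cite[Theorem~A]{CS23} identifies the image of the topological monodromy with the stabiliser of $\eta$ in the group of mapping classes that may permute the punctures. This stabiliser contains $\Mod(S)[\eta]$ with finite index.

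The index of $\eta$ at a zero of order $\kappa$ is $-\kappa<0$. So the image is finitely presented, by Theorem~\ref{thm:main} if $g\geq 10$ and by Theorem~\ref{thm:punctures} if $n\geq 3$. The group $\pi_1^{\mathrm{orb}}(\mathcal{H})$ is finitely generated, because $\mathcal{H}$ is a quasi-projective orbifold. The kernel of an epimorphism from a finitely generated group onto a finitely presented group is the normal closure of finitely many elements. This proves the first item.

Now consider an isolated plane curve singularity, not of type $A$ or $D$, whose Milnor fibre has genus at least five. By \cite[Theorem~A]{PCS21}, its geometric monodromy group is the stabiliser of the relative framing of the Milnor fibre given by the Hamiltonian vector field. The second item thus follows from Theorem~\ref{thm:main}.
\end{proof}

\addcontentsline{toc}{section}{References}
{\footnotesize
\begin{thebibliography}{GLU25}

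\bibitem[BB97]{BB97} M.~Bestvina and N.~Brady. Morse theory and finiteness properties of groups. \emph{Invent. Math.} 129, 1997.

\bibitem[BH99]{BH99} M.~Bridson and A.~Haefliger. \emph{Metric spaces of non-positive curvature}. Springer, 1999.

\bibitem[BNS87]{BNS87} R.~Bieri, W.~Neumann, and R.~Strebel. A geometric invariant of discrete groups. \emph{Invent. Math.} 90, 1987.

\bibitem[BR88]{BR88} R.~Bieri and B.~Renz. Valuations on free resolutions and higher geometric invariants of groups. \emph{Comment. Math. Helv.} 63, 1988.

\bibitem[Bro84]{Bro84} K.~Brown. Presentations for groups acting on simply-connected complexes. \emph{J. Pure Appl. Algebra} 32, 1984.

\bibitem[Bro87]{Bro87} K.~Brown. Finiteness properties of groups. \emph{J. Pure Appl. Algebra} 44, 1987.

\bibitem[Bro92]{Bro92} K.~Brown. The geometry of finitely presented infinite simple groups. In \emph{Algorithms and classification in combinatorial group theory}, MSRI Publ. 23, Springer, 1992.

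\bibitem[CEP22]{CEP22} T.~Church, M.~Ershov, and A.~Putman. On finite generation of the Johnson filtrations. \emph{J. Eur. Math. Soc.} 24, 2022.

\bibitem[Chi72]{Chi72} D.~Chillingworth. Winding numbers on surfaces, I. \emph{Math. Ann.} 196, 1972.

\bibitem[CS23]{CS23} A.~Calderon and N.~Salter. Framed mapping class groups and the monodromy of strata of abelian differentials. \emph{J. Eur. Math. Soc.} 25, 2023.

\bibitem[DPS09]{DPS09} A.~Dimca, \c{S}.~Papadima, and A.~Suciu. Non-finiteness properties of fundamental groups of smooth projective varieties. \emph{J. Reine Angew. Math.} 629, 2009.

\bibitem[EH18]{EH18} M.~Ershov and S.~He. On finiteness properties of the Johnson filtrations. \emph{Duke Math. J.} 167, 2018.

\bibitem[FM12]{FM12} B.~Farb and D.~Margalit. \emph{A primer on mapping class groups}. Princeton University Press, 2012.

\bibitem[FN62]{FN62} E.~Fadell and L.~Neuwirth. Configuration spaces. \emph{Math. Scand.} 10, 1962.

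\bibitem[Geo08]{Geo08} R.~Geoghegan. \emph{Topological methods in group theory}. Springer, 2008.

\bibitem[GLU25]{GLU25} A.~Genevois, A.~Lonjou, and C.~Urech. Asymptotically rigid mapping class groups III: Presentations and isomorphisms. arXiv:2510.11336, 2025.

\bibitem[Har86]{Har86} J.~Harer. The virtual cohomological dimension of the mapping class group of an orientable surface. \emph{Invent. Math.} 84, 1986.

\bibitem[HJ89]{HJ89} S.~Humphries and D.~Johnson. A generalization of winding number functions on surfaces. \emph{Proc. London Math. Soc.} 58, 1989.

\bibitem[Joh80]{Joh80} D.~Johnson. Spin structures and quadratic forms on surfaces. \emph{J. London Math. Soc.} 22, 1980.

\bibitem[Kaw18]{Kaw18} N.~Kawazumi. The mapping class group orbits in the framings of compact surfaces. \emph{Q. J. Math.} 69, 2018.

\bibitem[LP20]{LP20} Y.~Lekili and A.~Polishchuk. Derived equivalences of gentle algebras via Fukaya categories. \emph{Math. Ann.} 376, 2020.

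\bibitem[PCS21]{PCS21} P.~Portilla Cuadrado and N.~Salter. Vanishing cycles, plane curve singularities and framed mapping class groups. \emph{Geom. Topol.} 25, 2021.

\bibitem[Put23]{Put23} A.~Putman. Partial Torelli groups and homological stability. \emph{Compos. Math.} 159, 2023.

\bibitem[Ren88]{Ren88} B.~Renz. \emph{Geometrische Invarianten und Endlichkeitseigenschaften von Gruppen}. PhD thesis, Frankfurt, 1988.

\bibitem[RW14]{RW14} O.~Randal-Williams. Homology of the moduli spaces and mapping class groups of framed, $r$-Spin and Pin surfaces. \emph{J. Topol.} 7, 2014.

\bibitem[Wal10]{Wal10} K.~Walker. Quotient groups of the fundamental groups of certain strata of the moduli space of quadratic differentials. \emph{Geom. Topol.} 14, 2010.

\end{thebibliography}}

\end{document}
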